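\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\X{\mathbb X}
\def\E{\mathbb E}
\def\P{\mathbb P}
\DeclareMathOperator{\osc}{osc}
\def\qed{\hfill$\Box$\bigskip}

\begin{document}

\begin{center}
{\Large\bf Coupling for Burgers equations driven by white noise: equilibrium in time $L^{3/2}$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the conservative stochastic Burgers (KPZ) equation on a circle of length $L$ has mixing time of order exactly $L^{3/2}$, and spectral gap at least $cL^{-3/2}$. We prove the same for a class of lattice Burgers equations with general convex flux, for which no exact solution is known. The proofs are by coupling.
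\end{abstract}

\section{Introduction}

Consider the stochastic Burgers equation on a circle of length $L$,
\begin{equation}\label{sbe}
\partial_tu=\tfrac12\partial_x^2u+\tfrac12\partial_x(u^2)+\partial_x\xi,\qquad x\in\T=\R/L\Z,
\end{equation}
where $\xi$ is a space-time white noise. By a solution we mean $u=\partial_x\log Z$, where $Z$ is the mild It\^o solution of $\partial_tZ=\frac12\partial_x^2Z+Z\xi$ with a continuous positive initial datum. Consider also the lattice equations
\begin{equation}\label{lat}
du_j=\big(F(u_{j+1})-F(u_j)\big)dt+dB_{j+1}-dB_j,\qquad j\in\Z/L\Z,
\end{equation}
where the $B_j$ are independent Brownian motions. The flux $F$ is subject to the following condition.

\begin{Hypothesis}\label{hF}
$F\in C^2(\R)$, $F'>0$, and $a\le F''/F'\le b$ for some constants $0<a\le b$.
\end{Hypothesis}

For $F(u)=e^u$, equation \eqref{lat} describes the O'Connell--Yor polymer \cite{OY} and can be linearized. For other fluxes, such as $e^u+e^{2u}$, no exact solution is known.

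Both equations conserve the mean of $u$, which we take to be zero. Other values reduce to this one by a Galilean transformation in \eqref{sbe} and by a translation of $F$ in \eqref{lat}. The invariant measure $\pi$ is the white noise of mean zero for \eqref{sbe}, and a conditioned product measure for \eqref{lat}. Let $P_t$ be the transition semigroup and set
$$
d_L(t)=\sup_{u,v}\ \sup_A\,|P_t(u,A)-P_t(v,A)|.
$$
Our aim is to show that, for both equations and all large $L$,
\begin{equation}\label{main}
1-\frac{Ct}{L^{3/2}}\ \le\ d_L(t)\ \le\ C\exp\Big(-\frac{ct}{L^{3/2}}\Big),\qquad t\ge0,
\end{equation}
with $c,C>0$ independent of $L$. The norm of $P_t-\pi$ on each $L^p(\pi)$ obeys the same two bounds.

Da Prato, Debussche and Tubaro \cite{DDT} used a reflection coupling to prove exponential convergence for the Burgers equation forced by $\xi$ on a fixed interval. They did not estimate the rate. For reaction--diffusion equations, where their coupling time is bounded in mean uniformly in the initial data, they also deduced a spectral gap. For the conservative equation \eqref{sbe} with $L$ fixed, ergodicity and exponential convergence are known, see \cite{HM,GP2,Ro,GK}. The case of an interval is treated in \cite{Pa}. The best rate we know of is that of \cite{GP2}. It comes from the symmetric part of the generator and is of order $L^{-2}$.

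It has been expected since \cite{FNS,BKS} that the nonlinearity replaces the exponent $2$ by $3/2$. Gu and Komorowski \cite{GK} predict a gap of order $L^{-3/2}$ for \eqref{sbe}, and Parekh \cite{Pa} asks how the gap and the mixing time depend on $L$. A conjecture of Jara \cite[Conjecture 1.4]{SS} asserts that the mixing time is $L^{3/2}$, possibly up to logarithms, for general conservative systems on the circle whose current has nonzero curvature. The bounds \eqref{main} establish this, without logarithms, for the diffusions \eqref{lat}.

The closest earlier result is due to Schmid and Sly \cite{SS}. They found the order of the mixing time of the totally asymmetric exclusion process on the circle, using estimates for exactly solvable last passage percolation. Fluctuation exponents were obtained for \eqref{sbe} in \cite{BQS,DGK}. For a non-periodic version of \eqref{lat}, with essentially our class of fluxes, they were obtained by Landon, Noack and Sosoe \cite{LNS}. The expected scaling limit on the circle is constructed in \cite{ACS}. None of these results is used below.

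In Section 2 we drive all solutions by the same noise and show that their primitives agree up to $O(L^2/t)$ at time $t$. When $t$ is a large multiple of $L^{3/2}$, this is a small fraction of the equilibrium amplitude $L^{1/2}$. The main difficulty is to go from there to a distance $O(1)$ without losing a logarithm. A Girsanov argument, in the spirit of \cite{Ma}, then makes the solutions meet. Section 3 does this for \eqref{lat}, by comparing the characteristics of a stationary solution with those of its time reversal. Section 4 does it for \eqref{sbe}, by means of the jointly invariant measures of Corwin, Gu and Sorensen \cite{CGS}. There we also show that there is no cutoff.

Several tools come from last passage percolation: comparison with solutions of nearby slopes \cite{CP,BBS}, duality between coalescence and exit points \cite{Pi}, and the forcing of paths through a narrow region \cite{SS}. The random characteristics of Section 3 correspond to the pseudo-Gibbs measures of \cite{LNS}.

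Since the processes are not reversible, the lower bound in \eqref{main} does not give an upper bound on the asymptotic decay rate as $t\to\infty$. We do not prove such a bound.

\section{Construction of the coupling}

We work with the primitive $h$ of $u$. Let $\X$ be $\R$ or $\Z$. Let $C_\theta$ be the set of continuous $h\colon\X\to\R$ with $h(x+L)=h(x)+\theta L$, and put $\ell_\theta(x)=\theta x$. For $h\in C_0$ we write $\osc h=\max h-\min h$. The state space of $P_t$ is identified with $C_0$ modulo constants.

Solving the equation from all initial data with one noise gives random maps $S_{s,t}$, $s\le t$. We write $S_t=S_{0,t}$. In this section we use only the following properties, which will be checked for each equation. In (ii) and (iii), $g$ and $h$ may have different slopes.

\begin{Hypothesis}\label{hS}
\begin{enumerate}
\item[]
\item[(i)] $S_{s,t}$ maps each $C_\theta$ into itself, $S_{s,t}S_{r,s}=S_{r,t}$, $S_{s,s}h=h$, and $S_{s,t}h$ is continuous in $t$. Maps over disjoint time intervals are independent. Their law is invariant under translations of time and of space.

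\item[(ii)] If $g-h$ is nondecreasing, so is $S_tg-S_th$.

\item[(iii)] There is $a>0$ and, for each $t$, there are random probability measures $Q^h_y$ on $\X$ such that, with $\psi=S_tg-S_th$,
\begin{align}
\int e^{a(g-h)}\,dQ^h_y&\le e^{a\psi(y)},\label{Q1}\\
Q^g_y\otimes Q^h_{y'}\{(x,x'):x\ge x'\}&\le e^{a(\psi(y')-\psi(y))},\qquad y\le y'.\label{Q2}
\end{align}

\item[(iv)] For each $\theta$ there is an invariant probability $\pi_\theta$ on $C_\theta$ modulo constants, with $W(\theta):=\int\osc(h-\ell_\theta)\,d\pi_\theta<\infty$. If $h$ has law $\pi_\theta$ and is independent of the noise, then $\E[S_th(0)-h(0)]=\gamma(\theta)t$ for a finite constant $\gamma(\theta)$.
\end{enumerate}
\end{Hypothesis}

We set $\pi=\pi_0$, $\kappa=a^{-1}\log2$ and
$$
v(\theta,\beta)=\gamma(\theta+2\beta)-2\gamma(\theta+\beta)+\gamma(\theta).
$$
By \eqref{Q1} and Jensen's inequality,
\begin{equation}\label{conv}
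S_tg(y)-S_th(y)\ge\int(g-h)\,dQ^h_y .
\end{equation}
Hence $h\mapsto S_th(y)$ is convex. Moreover, if $g$ and $h$ have the same slope,
\begin{equation}\label{comp}
\min(g-h)\le S_tg-S_th\le\max(g-h).
\end{equation}
The quantity we want to estimate is
$$
D_{s,t}=\sup_{g,h\in C_0}\osc(S_{s,t}g-S_{s,t}h),\qquad D_t=D_{0,t}.
$$

Fix $\beta$ such that $\mu:=\beta L\ge\kappa$, and define
$$
J_t(h)=S_t(h+\ell_\beta)(0)-S_th(0).
$$
This is the flux through the origin of a mass $\mu$ added to $u$. Call a function $\psi$ {\em almost increasing} if $\psi(y)\le\psi(y')+\kappa$ whenever $y\le y'\le y+L$. If such a $\psi$ belongs to $C_\theta$, its increments over intervals of length at most $L$ lie in $[-\kappa,\theta L+\kappa]$.

\begin{Lemma}\label{cross}
For each $t$, almost surely, the following holds for all $g,h$.
\begin{enumerate}
\item[(i)] If $J_t(g)\ge J_t(h)+3\mu$, then $S_t(g+\ell_\beta)-S_th$ is almost increasing.
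\item[(ii)] If $g$ and $h$ have the same slope, then $|J_t(g)-J_t(h)|\le8\mu$.
\end{enumerate}
\end{Lemma}
{\bf Proof.} (i) By periodicity we may take $0\le y\le y'\le2L$. For every $f$, the function $S_t(f+\ell_\beta)-S_tf$ is nondecreasing and belongs to $C_\beta$. On $[0,2L]$ it therefore lies between $J_t(f)$ and $J_t(f)+2\mu$. By \eqref{Q1},
$$
Q^{g+\ell_\beta}_y\otimes Q^h_{y'}\{x<x'\}
\le\int e^{-a\ell_\beta}dQ^{g+\ell_\beta}_y\int e^{a\ell_\beta}dQ^h_{y'}
\le e^{a(J_t(h)+2\mu-J_t(g))}\le\tfrac12 .
$$
The complementary event has probability at least $1/2$, and \eqref{Q2} gives the claim.

(ii) Suppose $J_t(g)-J_t(h)>4\mu$. This difference is continuous in time and starts from $0$. So it lies in $[3\mu,4\mu]$ at some rational time $s<t$, and (i) applies at that time. Subtract from $S_s(g+\ell_\beta)-S_sh$ either $S_s(g+\ell_\beta)-S_sg$ or $S_s(h+\ell_\beta)-S_sh$, whose increments over intervals of length at most $L$ lie in $[0,\mu]$. We find that both
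$$
S_sg-S_sh\quad\mbox{and}\quad S_s(g+\ell_\beta)-S_s(h+\ell_\beta)
$$
have oscillation at most $\mu+\kappa\le2\mu$. By \eqref{comp}, the value of each at the origin changes by at most $2\mu$ after time $s$. Thus $J_t(g)-J_t(h)\le8\mu$. \qed

\begin{Proposition}\label{sand}
Suppose $v=v(\theta,\beta)>0$. There is an absolute constant $C$ such that, with probability at least $1-C\mu/(vt)$,
\begin{equation}\label{ord}
S_tg-S_th\mbox{ is almost increasing for all }h\in C_\theta,\ g\in C_{\theta+2\beta}.
\end{equation}
If \eqref{ord} holds with $\theta=0$, then $D_t\le4\mu$.
\end{Proposition}
{\bf Proof.} Put $\Gamma_t=J_t(\ell_{\theta+\beta})-J_t(\ell_\theta)$, which is nonnegative by convexity. By Lemma \ref{cross}, \eqref{ord} holds as soon as $\Gamma_t\ge19\mu$.

Consider triples $h^i\in C_{\theta+i\beta}$, $i=0,1,2$, such that $h^1-h^0$ and $h^2-h^1$ are nondecreasing. The flow preserves this set. By \eqref{comp} it defines on it a continuous Feller process, which is therefore strong Markov. Let $A_t$ be the increment of $(h^2-2h^1+h^0)(0)$ over $[0,t]$. The function $h^{i+1}-h^i-\ell_\beta$ differs by at most $\mu$ from its value at the origin. So \eqref{comp} and Lemma \ref{cross}(ii) give
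\begin{equation}\label{AG}
|A_t-\Gamma_t|\le18\mu\qquad\mbox{for every initial triple}.
\end{equation}
For the triple of linear functions $A=\Gamma$. Applying \eqref{AG} from time $s$ on, we get $|\E\Gamma_{s+t}-\E\Gamma_s-\E\Gamma_t|\le18\mu$. Also $\E\Gamma_t/t\to v$, by (iv) and \eqref{comp}. Hence $|\E\Gamma_t-vt|\le18\mu$. Since $\Gamma_t\ge0$, every initial triple satisfies
\begin{equation}\label{Amean}
\E A_t\ge vt-36\mu,\qquad \E|A_t|\le vt+36\mu .
\end{equation}

We improve the second bound by the classical John--Nirenberg argument. Let $t_0=144\mu/v$ and $M=324\mu$, so that $\E|A_s|\le M$ for $s\le2t_0$. Let $\sigma$ be the first time at which $|A|=6M$. On $\{\sigma\le2t_0\}$ we have $|A_{2t_0}-A_\sigma|\le2M$ with conditional probability at least $1/2$. Therefore
$$
\P(\sigma\le2t_0)\le2\,\P(|A_{2t_0}|\ge4M)\le\tfrac12 .
$$
By iteration, $\P(\sup_{s\le2t_0}|A_s|\ge6kM)\le2^{-k}$. Thus $\E A_s^2\le C\mu^2$ for $s\le2t_0$, uniformly in the initial triple.

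We may assume $t\ge t_0$. Split $[0,t]$ into $n$ intervals of equal length $s\in[t_0,2t_0]$. Each increment of $\Gamma$ has conditional mean at least $3vs/4$, by \eqref{Amean}, and conditional variance at most $C\mu^2$. Since $19\mu\le vt/4$, Chebyshev's inequality yields
$$
\P(\Gamma_t<19\mu)\le\frac{Cn\mu^2}{(vt)^2}\le\frac{C\mu}{vt}.
$$

Finally, suppose \eqref{ord} holds with $\theta=0$ and let $g,h\in C_0$. The increments of $S_t\ell_{2\beta}-S_tg$ and of $S_t\ell_{2\beta}-S_th$ over intervals of length at most $L$ lie in $[-\kappa,2\mu+\kappa]$. So $D_t\le2\mu+2\kappa\le4\mu$. \qed

The next result gives the lower bounds. It says that a large sawtooth cannot disappear quickly.

\begin{Proposition}\label{low}
Let $\theta>0$, $\alpha=\theta L/2$ and $W=\max\{W(0),W(\theta),W(-\theta)\}$. Put $z(x)=-\theta\,{\rm dist}(x,L\Z)$ and $\varphi(h)=\min\{\alpha^{-1}\osc h,1\}$. Then
$$
P_t\varphi(z)-\pi(\varphi)\ge\frac12-\frac1\alpha\Big(\frac t2\,v(-\theta,\theta)+6W+\kappa+\theta\Big).
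$$
\end{Proposition}
{\bf Proof.} Let $M_\pm=\max(S_t\ell_{\pm\theta}-\ell_{\pm\theta})$. Comparison with the stationary solutions gives
$$
\E M_\pm\le\gamma(\pm\theta)t+2W,\qquad \E\,(S_t0)(0)\ge\gamma(0)t-W,\qquad\E\osc S_t0\le2W.
$$
Since $z\le\max\{\ell_\theta-2\alpha,\ell_{-\theta}\}$, we have $e^{a(\ell_\theta-2\alpha-z)}+e^{a(\ell_{-\theta}-z)}\ge1$. Integrating against $Q^z_y$ and using \eqref{Q1}, we get
$$
S_tz(y)\le\kappa+\max\{M_++\theta y-2\alpha,\ M_--\theta y\},\qquad y\in\X.
$$
Hence $\min S_tz\le\kappa+\theta-\alpha+(M_++M_-)/2$.

Next apply \eqref{conv} at $y=0$, with $h=0$ and $g$ a translate of $z$, and average over the translates. The mean of $z$ is at least $-\alpha/2$. By translation invariance, $\E\max S_tz\ge\E\,(S_t0)(0)-\alpha/2$. Altogether,
$$
\E\osc S_tz\ge\frac\alpha2-\frac t2\,v(-\theta,\theta)-3W-\kappa-\theta .
$$
By \eqref{comp}, $\osc S_tz\le\alpha+\osc S_t0$, so that $\alpha\varphi(S_tz)\ge\osc S_tz-\osc S_t0$. It remains to note that $\pi(\varphi)\le W/\alpha$. \qed

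\section{Lattice equations with general flux}

In this section $\X=\Z$ and $u_j=\nabla h_j=h_{j+1}-h_j$. Equation \eqref{lat} becomes
\begin{equation}\label{lath}
dh_j=F(\nabla h_j)\,dt+dB_j,\qquad B_{j+L}=B_j.
\end{equation}
Constants may depend on $F$, but never on $L$.

\begin{Theorem}\label{thlat}
Assume Hypothesis \ref{hF}. There are $c,C,L_0>0$ such that, for all $L\ge L_0$, $t\ge0$ and $p\in[1,\infty]$, both $d_L(t)$ and $\|P_t-\pi\|_{L^p(\pi)\to L^p(\pi)}$ lie between
$$
1-CtL^{-3/2}\qquad\mbox{and}\qquad C\exp(-ctL^{-3/2}).
$$
\end{Theorem}

We shall show that the characteristics of a stationary solution all pass through one short arc, up to an error $e^{-c\sqrt L}$. The same is true for the time reversed solution. With positive probability the two arcs are disjoint, and then all characteristics coalesce. The error is small enough for this to remain true for every nearby solution.

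\subsection{Characteristics}

If $h(0)\in C_\theta$, the periodic function $h_j-\theta j-B_j$ solves an ordinary differential equation. Its time derivative is at most $F(\theta+\osc B)$ at a maximum, and at least $F(\theta-\osc B)$ at a minimum. So solutions are global and Hypothesis \ref{hS}(i) holds. The difference $\psi=g-h$ of two solutions satisfies
\begin{equation}\label{diff}
\dot\psi_j=F(u_j+\nabla\psi_j)-F(u_j)=\tilde r_j\nabla\psi_j,\qquad u=\nabla h,
\end{equation}
with positive, continuous, $L$-periodic coefficients $\tilde r_j(t)$. The equation for $\nabla\psi$ preserves nonnegativity, which gives (ii).

A {\em characteristic} of $h$ is a walk on $\Z$ which runs backward in time and, given $h$, jumps from $j$ to $j+1$ at rate $r_j(t)=F'(u_j(t))$. Let $Q^h_y$ be the law at time $0$ of the characteristic started from $y$ at time $t$. Linearizing \eqref{lath}, we see that
\begin{equation}\label{lin}
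\frac d{ds}S_t(h+s\psi)(y)=\int\psi\,dQ_y^{h+s\psi}.
\end{equation}

\begin{Lemma}\label{char}
The measures $Q^h_y$ satisfy \eqref{Q1} and \eqref{Q2}. Moreover, let $g,h$ be solutions in $C_0$ and let $q=1+a/b$. The density $\mathcal L$ of the path law of a characteristic of $g$ on $[0,t]$, with respect to that of the characteristic of $h$ with the same starting point, satisfies
\begin{equation}\label{renyi}
E\,\mathcal L^q\le\exp\big(a\osc(g(0)-h(0))\big).
\end{equation}
Here $E$ is the expectation over the characteristic of $h$, with the noise fixed.
\end{Lemma}
{\bf Proof.} Fix $u$ and let $k(w)=\log F'(u+w)-\log F'(u)$, so that $a\le k'\le b$. For all real $w$,
$$
F(u+w)-F(u)=F'(u)\int_0^we^{k}\ \ge\ F'(u)\,\frac{e^{aw}-1}a .
$$
By \eqref{diff}, $\frac d{dt}e^{a\psi_j}\ge r_j(e^{a\psi_{j+1}}-e^{a\psi_j})$. So $e^{a\psi}$ is a supermartingale along a characteristic of $h$, which gives \eqref{Q1}. Likewise $e^{-a\psi}$ is a supermartingale along a characteristic of $g$. Take the two characteristics independent, started from $y'$ and $y$ respectively. The product of the two supermartingales equals $1$ when the walks meet, and they must meet on the event in \eqref{Q2}. Optional stopping proves \eqref{Q2}.

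Put $\varrho_j=F'(\nabla g_j)/F'(u_j)$. Let $U_j(t)$ be the expectation of $\mathcal L^qe^{-a\psi(0)}$, where the characteristic starts from $j$ at time $t$ and $\psi(0)$ is evaluated at its endpoint. By the Feynman--Kac formula,
$$
\dot U_j=r_j\big[\varrho_j^qU_{j+1}-U_j-q(\varrho_j-1)U_j\big].
$$
The function $e^{-a\psi}$ is a supersolution of this system provided that, for all $u$ and $w$,
$$
R(w):=e^{qk(w)-aw}-1-q(e^{k(w)}-1)+a\int_0^we^k\le0 .
$$
Now $R(0)=0$ and $R'=(qk'-a)\,e^k\,(e^{(a/b)k-aw}-1)$. The first two factors are positive and the last has the sign of $-w$. So $R\le0$, and $U\le e^{-a\psi}$. Together with \eqref{comp} this gives \eqref{renyi}. \qed

\subsection{Estimates at equilibrium}

Let $V'=F$ and $\mathcal E=\sum_{j=1}^LV(u_j)$. Let $\pi_\theta$ have density proportional to $e^{-\mathcal E}$ on the hyperplane $\sum u_j=\theta L$. The drift in \eqref{lath} is the sum of $-\frac12\partial_{h_j}\mathcal E$ and of $\frac12(F(u_j)+F(u_{j-1}))$. The second vector field is divergence free and preserves $\mathcal E$. Hence $\pi_\theta$ is invariant, and the time reversed process has drift $-F(u_{j-1})$. It follows that, if $h$ is a stationary solution, then
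\begin{equation}\label{rev}
\hat h_j(t)=-h_{-j}(-t)\quad\mbox{has the same law as $h$, modulo constants.}
\end{equation}
Note also that $\gamma(\theta)=\int F(u_1)\,d\pi_\theta$.

\begin{Lemma}\label{equil}
Hypothesis \ref{hS}(iv) holds. As $L\to\infty$, uniformly in $|\theta|\le1$,
$$
W(\theta)\le C\sqrt L,\qquad\int F'(u_1)\,d\pi_\theta\le C,\qquad
\gamma(\theta)=\lambda(\theta)+\frac{\lambda_1(\theta)}L+o\Big(\frac1L\Big),
$$
where $\lambda,\lambda_1$ are smooth, do not depend on $L$, and $\lambda''>0$.
\end{Lemma}
{\bf Proof.} For $\lambda>F(-\infty)$ let $\nu_\lambda$ be the probability with density proportional to $e^{\lambda u-V(u)}$. Its mean is a smooth increasing function of $\lambda$ with range $\R$. Let $\lambda(\theta)$ be the inverse function, and let $k_2,k_3$ be the second and third cumulants of $\nu=\nu_{\lambda(\theta)}$. Then $\pi_\theta$ is $\nu^{\otimes L}$ conditioned on $\sum u_j=\theta L$.

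Let $p_n$ be the density of a centered sum of $n$ independent variables of law $\nu$. The density of $\nu$ has exponential tails and an integrable derivative. So the local Edgeworth expansion applies to $p_n$ and $p_n'$, locally uniformly in $\theta$:
$$
\sup p_n\le Cn^{-1/2},\qquad p_n(0)\ge cn^{-1/2},\qquad
\frac{p_n'(0)}{p_n(0)}=-\frac{k_3}{2k_2^2\,n}+o\Big(\frac1n\Big).
$$
By the first two bounds, any $\lceil L/2\rceil$ of the $u_j$ have under $\pi_\theta$ a density at most $C$ with respect to the product measure. Doob's inequality then bounds $W(\theta)$. The second estimate follows from $\int F'd\nu=\int(F-\lambda)^2d\nu<\infty$. Differentiating one factor in the convolution $p_L$ gives $\gamma(\theta)=\lambda(\theta)-p_L'(0)/p_L(0)$, whence the expansion of $\gamma$.

Since $\lambda''=-k_3/k_2^3$, it remains to show that $k_3<0$. The polynomial
$$
P(u)=(u-\theta)^2-(k_3/k_2)(u-\theta)-k_2
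$$
has two real roots and is orthogonal in $L^2(\nu)$ to affine functions. Subtracting from the strictly convex function $F$ its chord through these roots, we see that $\int FP\,d\nu>0$. An integration by parts gives $\int FP\,d\nu=\int P'd\nu=-k_3/k_2$. \qed

For $\beta=\varepsilon/\sqrt L$ with $\varepsilon$ fixed, the lemma gives $v(0,\beta)\sim\lambda''(0)\varepsilon^2/L$. By Proposition \ref{sand}, for every $\varepsilon>0$ there is $K$ such that
\begin{equation}\label{macro}
\P\big(D_{KL^{3/2}}>\varepsilon\sqrt L\big)\le\varepsilon\qquad\mbox{for all large }L.
\end{equation}

We also need to shift $\pi$. Let $\chi\in C_0$ with $|\nabla\chi|\le1$, and let $\pi^\chi$ be the law of $h+\chi$ when $h$ has law $\pi$. Its relative entropy satisfies
\begin{equation}\label{CM}
H(\pi^\chi|\pi)=\int\big(\mathcal E(h+\chi)-\mathcal E(h)\big)d\pi\le C\sum_{j=1}^L(\nabla\chi_j)^2 .
\end{equation}
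Indeed, the first order term in Taylor's formula has mean zero, and $F'(u+w)\le e^bF'(u)$ for $|w|\le1$. Recall that the entropy inequality gives, for $0\le f\le1$ and $r>0$,
\begin{equation}\label{ent}
r\,\pi^\chi(f)\le H(\pi^\chi|\pi)+\log\big(1+e^r\pi(f)\big).
\end{equation}
Thus, when the entropy is bounded, a positive lower bound on $\pi^\chi(f)$ implies one on $\pi(f)$.

\subsection{Coalescence of characteristics}

We write $e(j)=\exp(2\pi ij/L)$.

\begin{Lemma}\label{loc}
For every $\delta\in(0,1)$ there are $\rho_0,K>0$ with the following property. Let $L$ be large, let $T=KL^{3/2}$, and let $Q_y$ be the law at time $0$ of the characteristic of a stationary solution started from $y$ at time $T$. With probability at least $1-\delta$, there is $m\in\mathbb C$ such that
$$
Q_y\{j:|e(j)-m|>\delta\}\le\exp(-\rho_0\sqrt L)\qquad\mbox{for all }y .
$$
\end{Lemma}
{\bf Proof.} Let $h$ be the initial datum and let $\chi$ be the real or the imaginary part of $e$. The function $G(s)=S_T(h+s\chi)(0)$ is convex and $1$-Lipschitz. Let $r=\rho\sqrt L$ and
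$$
\Delta_k=G((k+1)r)-2G(kr)+G((k-1)r)\ge0 .
$$
Then $\Delta_1+\dots+\Delta_n\le2r$, so $\P(\Delta_k>\delta r/4)\le8/(n\delta)$ for some $k\le n$. Now $\Delta_k$ is $\Delta_0$ with $h$ replaced by $h+kr\chi$. By \eqref{CM} and Pinsker's inequality, this replacement changes probabilities by at most $Cn\rho$. Choosing $n$ large and then $\rho$ small, independently of $T$, we get $\P(\Delta_0>\delta r/4)\le\delta/4$. By \eqref{macro} we can then choose $K$ so that $\P(D_T>\delta r/8)\le\delta/2$.

Put $m_\chi=(G(r)-G(-r))/(2r)$. For every $y$ we have
$$
S_T(h\pm r\chi)(y)-S_Th(y)\le G(\pm r)-G(0)+D_T=\pm rm_\chi+\tfrac12\Delta_0+D_T .
$$
Outside the exceptional events, \eqref{Q1} therefore gives $\int e^{\pm ar(\chi-m_\chi)}dQ_y\le e^{a\delta r/4}$. Hence $Q_y\{|\chi-m_\chi|>\delta/2\}\le2e^{-a\delta r/4}$. Combining the two choices of $\chi$, we obtain the lemma with $\rho_0=a\delta\rho/8$. \qed

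From now on $h$ is a stationary solution on an interval containing $[-T,T]$. A {\em dual characteristic} is a walk which runs forward in time and jumps from $j$ to $j-1$ at rate $r_{j-1}(t)$. Since $\nabla\hat h_j(t)=u_{-j-1}(-t)$, dual characteristics are exactly the reflections of the characteristics of $\hat h$. Let $Q^*_x$ be the law at time $0$ of the dual characteristic started from $x$ at time $-T$. By \eqref{rev}, Lemma \ref{loc} holds for $Q^*$ as well.

Given the trajectory of $h$, let $X$ and $X^*$ be independent, with laws $L^{-1}\sum_{y=1}^LQ_y$ and $L^{-1}\sum_{x=1}^LQ^*_x$.

\begin{Lemma}\label{sep}
There is $c_0\in(0,1)$ such that, for all large $L$ and all $T$,
$$
\P\big(|e(X)-e(X^*)|\ge c_0\big)\ge c_0 .
$$
\end{Lemma}
{\bf Proof.} Let $\chi={\rm Re}\,e$ and $\epsilon^2=\E(\chi(X)-\chi(X^*))^2$. It suffices to bound $\epsilon$ from below, and we may assume $\epsilon^2\le1/8$.

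For $g\in C_0$ define
$$
\Phi(g)=\frac1L\sum_{y=1}^L\E\,S_Tg(y),\qquad f(g)=\frac1L\sum_{y=1}^L\E\int\chi\,dQ^g_y .
$$
By \eqref{conv}, for $s>0$,
\begin{equation}\label{mono}
f(g)\le\frac{\Phi(g+s\chi)-\Phi(g)}s\le f(g+s\chi).
\end{equation}
Translation invariance gives $f(0)=0$, so $\Phi(s\chi)\ge\Phi(0)$. Then \eqref{comp} and \eqref{mono} give $f(g+s\chi)\ge-s^{-1}\osc g$. Set $f^*(g)=f(\hat g)$, where $\hat g_j=-g_{-j}$. As $\chi$ is even, \eqref{mono} shows that $f^*(g)\ge f^*(g+s\chi)$. Consequently
\begin{equation}\label{neg}
f^*(g)\ge-s^{-1}\osc g-|f-f^*|(g+s\chi).
\end{equation}

Given $h(0)$, the variables $\chi(X)$ and $\chi(X^*)$ are independent by the Markov property. Their conditional means are $f(h(0))$ and, by \eqref{rev}, $f^*(h(0))$. So $\pi(|f-f^*|)\le\epsilon$. Also $X^*$ is uniform modulo $L$, so that $\pi(f^*)=0$ and
$$
\epsilon^2\ge\E\,{\rm Var}\big(\chi(X^*)\,|\,h(0)\big)=\tfrac12-\pi\big((f^*)^2\big)\ge\tfrac12-\pi(|f^*|).
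$$
The negative part of $f^*$ therefore has mean at least $3/16$. Taking $s=16W(0)$ in \eqref{neg}, we get $\pi^{s\chi}(|f-f^*|)\ge1/8$. By \eqref{CM}, $H(\pi^{s\chi}|\pi)\le Cs^2/L\le C$. So \eqref{ent} gives $\pi(|f-f^*|)\ge c$, and $\epsilon\ge c$. \qed

\begin{Proposition}\label{coal}
There are $K,c>0$ such that $\P(D_{KL^{3/2}}\le1)\ge c$ for all large $L$.
\end{Proposition}
{\bf Proof.} Take $\delta=c_0/10$, take $\rho_0$ and $T$ from Lemma \ref{loc}, and put $\eta=\exp(-\rho_0\sqrt L)$. We may assume $2\eta\le\delta$. By Lemmas \ref{loc} and \ref{sep}, with probability at least $c_0-3\delta\ge c_0/2$, the conclusion of Lemma \ref{loc} holds for both $Q$ and $Q^*$, with centers at distance at least $8\delta$. On this event $\Omega_1$ there are disjoint arcs $I,I^*$ of $\Z/L\Z$ such that, modulo $L$,
\begin{equation}\label{arcs}
Q_y(I)\ge1-\eta,\qquad Q^*_x(I^*)\ge1-\eta\qquad\mbox{for all }x,y .
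\end{equation}

We claim that on $\Omega_1$ any two independent characteristics of $h$, started at time $T$, meet modulo $L$ by time $-T$, except with probability $4\eta$.

Fix $x$, and let $\zeta_j(t)$ be the probability that the characteristic started from $j$ at time $t$ is in $[x,\infty)$ at time $-T$. Then $\dot\zeta_j=r_j\nabla\zeta_j$. So $w_j=\zeta_j-\zeta_{j-1}$ solves
$$
\dot w_j=r_jw_{j+1}-r_{j-1}w_j,\qquad w(-T)=\delta_x .
$$
This is the forward equation of the dual characteristic, and hence
$$
\zeta_{y'}(0)-\zeta_y(0)=Q^*_x\big((y,y']\big),\qquad y<y'.
$$
If $y$ and $y'$ lie in the same lift of $I$ to $\Z$, this is at most $\eta$ for every $x$. Let $Y,Y'$ be the positions at time $-T$ of independent characteristics started from $y,y'$ at time $0$. Exchanging the paths after their first meeting shows that the probability of not meeting is $E\,{\rm sign}(Y'-Y)$. The distribution functions of $Y$ and $Y'$ differ by at most $\eta$, so this is at most $2\eta$. The claim follows from \eqref{arcs} and periodicity.

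We now pass to other solutions. Let $\varepsilon=\min\{c_0/4,\ \rho_0(q-1)/(4a)\}$. By \eqref{macro} there is a constant multiple $T'$ of $L^{3/2}$ such that
$$
\Omega_2=\{D_{-T-T',-T}\le\varepsilon\sqrt L\}
$$
has probability at least $1-c_0/4$. We take $h$ stationary from time $-T-T'$ on, and work on $\Omega_1\cap\Omega_2$. Let $g$ be any solution in $C_0$ started at that time. Then $\psi=g(-T)-h(-T)$ has oscillation at most $\varepsilon\sqrt L$.

For $s\in[0,1]$ consider the solution started from $h(-T)+s\psi$. By the claim, \eqref{renyi} and H\"older's inequality, two independent characteristics of this solution fail to meet modulo $L$ in $[-T,T]$ with probability at most
$$
\big(e^{2a\varepsilon\sqrt L}\big)^{1/q}(4\eta)^{1-1/q}\le4e^{-c\sqrt L}.
$$
Their laws at time $-T$, modulo $L$, are thus within $4e^{-c\sqrt L}$ in total variation. Integrating \eqref{lin} in $s$, we obtain for large $L$
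$$
\osc(g(T)-h(T))\le4\varepsilon\sqrt L\,e^{-c\sqrt L}\le\tfrac12 .
$$
So $D_{-T-T',T}\le1$ with probability at least $c_0/4$. \qed

\subsection{Convergence to equilibrium}\label{concl}

We now prove Theorem \ref{thlat}. Suppose first that $0\le g(0)-h(0)\le1$. Let $h$ solve \eqref{lath}, and let $g$ solve it on $[0,L)$ with the additional drift $-\psi$, where $\psi=(g-h)/(L-t)$. Then $\dot\psi_j=\tilde r_j\nabla\psi_j$ with $\tilde r_j>0$. Hence $0\le\psi\le1/L$ and $g(L)=h(L)$. By Girsanov's theorem, the drift is removed by a change of measure with relative entropy at most $1/2$. By Pinsker's inequality, the laws $P_L(g(0),\cdot)$ and $P_L(h(0),\cdot)$ are within $1/2$ in total variation.

Together with Proposition \ref{coal}, this gives $d_L(KL^{3/2}+L)\le1-c/2$. Since $d_L$ is nonincreasing and submultiplicative, the upper bound on $d_L$ follows. The norm of $P_t-\pi$ on $L^\infty(\pi)$ is at most $2d_L(t)$. By \eqref{rev} the same is true for the adjoint, and so on $L^1(\pi)$. The other values of $p$ follow by interpolation.

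For the lower bounds we apply Proposition \ref{low} with $\theta=\Lambda/\sqrt L$. By Lemma \ref{equil}, $v(-\theta,\theta)\le C\Lambda^2/L$ for large $L$. Hence
$$
P_t\varphi(z)-\pi(\varphi)\ge\tfrac12-C\big(\Lambda tL^{-3/2}+\Lambda^{-1}+L^{-1}\big).
$$
We fix $\Lambda$ and then $s_0>0$ so that $\alpha\ge16W(0)$ and the right side is at least $1/4$ for $t\le s_0L^{3/2}$ and large $L$. For such $t$ we have $d_L(t)\ge1/4$.

By \eqref{comp}, we also have $P_t\varphi-\pi(\varphi)\ge1/8$ on the set $\{h:\osc(h-z)\le\alpha/8\}$. This set has $\pi^z$-measure at least $1/2$. By \eqref{CM} and \eqref{ent}, its $\pi$-measure is bounded below.

So each quantity $N(t)$ in the theorem is at least some $c>0$ for $t\le s_0L^{3/2}$. For such $t>0$ take $n=\lfloor s_0L^{3/2}/t\rfloor$. Submultiplicativity gives $N(t)\ge N(nt)^{1/n}\ge c^{1/n}\ge1-CtL^{-3/2}$. For the other values of $t$ the bound is trivial if $C\ge1/s_0$. \qed

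\section{Burgers equation}

We return to \eqref{sbe}, with $\X=\R$ and $h=\log Z$.

\begin{Theorem}\label{thsbe}
The bounds of Theorem \ref{thlat} hold for equation \eqref{sbe}, with absolute constants. Moreover,
\begin{equation}\label{nocut}
\sup_{L\ge1}d_L(sL^{3/2})<1\qquad\mbox{for every }s>0 .
\end{equation}
\end{Theorem}

In particular, for every small $s>0$, the distance $d_L(sL^{3/2})$ stays away from both $0$ and $1$ as $L\to\infty$. So there is no cutoff.

\subsection{Known facts}

Let $B$ denote a standard Brownian bridge on $[0,L]$, extended periodically. We use the following results.

\begin{enumerate}
\item[(a)] The flow satisfies Hypothesis \ref{hS}(i), and
$$
e^{S_{s,t}h(y)}=\int_\R e^{h(x)}Z_{s,t}(x,y)\,dx,
$$
where $Z_{s,t}$ is continuous and positive and $Z_{s,t}(x+L,y+L)=Z_{s,t}(x,y)$. The transposed kernel has the same law. The function $S_t\ell_\theta-\ell_\theta-\theta^2t/2$ has the law of $S_t0$, whose values are integrable. See \cite{CGS,GK}.

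\item[(b)] For $x\le x'$ and $y\le y'$,
$$
Z_{s,t}(x,y')Z_{s,t}(x',y)\le Z_{s,t}(x,y)Z_{s,t}(x',y').
$$
For mollified noise this is the Karlin--McGregor path switching inequality in the Feynman--Kac formula, and it passes to the limit.

\item[(c)] The law $\pi_\theta$ of $\ell_\theta+B$ is invariant. More generally \cite[Theorem 1.3]{CGS}, let $f^\pm$ be independent with laws $\pi_{\pm\theta}$, and put
$$
h^-=f^-,\qquad h^+(y)=f^-(y)+\log\int_y^{y+L}e^{f^+-f^-}dx .
$$
Then the law of $(h^-,h^+)$, each function taken modulo constants, is invariant under the flow. (The theorem is stated on the unit circle for every noise strength. Our form follows by scaling.)

\item[(d)] The time reversal of the stationary solution of \eqref{sbe} solves the same equation with the opposite nonlinearity \cite{GP1}. Thus, if $B$ is independent of the noise, the pairs $(B,S_tB)$ and $(-S_tB,-B)$ have the same law modulo constants.
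\end{enumerate}

Hypothesis \ref{hS} holds with $a=1$ and $Q^h_y(dx)=e^{h(x)-S_th(y)}Z_{0,t}(x,y)\,dx$. Indeed, \eqref{Q1} is an equality, while (ii) and \eqref{Q2} follow by applying (b) under the double integral. By (a) and (c),
\begin{equation}\label{vW}
v(\theta,\beta)=\beta^2,\qquad W(\theta)=C\sqrt L .
\end{equation}

\subsection{Coupling of all solutions}

We fix $s>0$ and put $T=sL^{3/2}$. Constants may depend on $s$, but not on $L\ge1$. We first show that all solutions nearly agree on an arc of length comparable to $L$.

\begin{Lemma}\label{flat}
There are $M>0$ and $n\ge2$ such that the event
$$
\Omega_M=\{\osc S_Th\le M\sqrt L\ \mbox{ for all }h\in C_0\}
$$
has probability at least $3/4$, and the following holds for some deterministic arc $I$ of length $L/n$. With probability at least $1/(2n)$, the event $\Omega_M$ occurs and, for all $g,h\in C_0$, the oscillation of $S_Tg-S_Th$ on $I$ is at most $\log8$.
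\end{Lemma}
{\bf Proof.} Take $\beta=\Lambda/\sqrt L$. By \eqref{vW} and Proposition \ref{sand}, we can fix $\Lambda\ge1$ so that \eqref{ord} holds at time $T$ for both $\theta=0$ and $\theta=-2\beta$, with probability at least $7/8$. On this event $D_T\le4\Lambda\sqrt L$. Since $\E\osc S_T0\le2W(0)$, this event and $\Omega_M$ occur together with probability at least $3/4$ when $M$ is large.

Let $(h^-,h^+)$ be as in (c), with slopes $\pm2\beta$ and independent of the noise. Put $G=S_Th^+-S_Th^-$. By the two instances of \eqref{ord}, for $g,h\in C_0$ and $y\le y'\le y+L$,
\begin{equation}\label{sq}
(S_Tg-S_Th)(y')-(S_Tg-S_Th)(y)\le G(y')-G(y)+\log4 .
\end{equation}
Modulo constants, $G$ has the law of the increasing function
$$
y\mapsto\log\int_y^{y+L}\exp\big(\sqrt L\,Y(x/L)\big)dx,\qquad Y(x)=4\Lambda x+\sqrt2\,B^1(x),
$$
where $B^1$ is a periodic Brownian bridge of length $1$.

Almost surely, $Y$ is continuous and is not nondecreasing on $[0,1]$. So for some $n$ independent of $L$, with probability at least $7/8$, there are $0\le i<j<n$ such that
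$$
\min_{[i/n,(i+1)/n]}Y\ge\max_{[j/n,(j+1)/n]}Y .
$$
In that case the integral above at most doubles as $y+L$ runs through $I_j=[jL/n,(j+1)L/n]$. The increments of $G$ are periodic. Hence, with probability at least $7/8$, $G$ increases by at most $\log2$ on one of the $n$ arcs $I_j$.

All these events occur together with probability at least $1/2$. The lemma follows from \eqref{sq} by choosing the most likely $j$. \qed

Next we show that the noise can concentrate every solution on $I$.

\begin{Lemma}\label{bump}
There is $c>0$ such that, with probability at least $c$,
\begin{equation}\label{conc}
\int_{\T\setminus I}e^{S_{2T}f}\le e^{-M\sqrt L}\int_Ie^{S_{2T}f}\qquad\mbox{for all }f\in C_0 .
\end{equation}
\end{Lemma}
{\bf Proof.} Let $\mathcal A$ be the set of $f\in C_0$ with $\int_{\T\setminus I}e^f\le e^{-3M\sqrt L}\int_Ie^f$. It contains every $f$ whose minimum on the middle third of $I$ exceeds its maximum outside $I$ by $(3M+\log3n)\sqrt L$. By Brownian scaling, $\pi(\mathcal A)$ is bounded below uniformly in $L$.

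Let $B$ be independent of the noise. By (d) and Lemma \ref{flat},
$$
\P\big(\osc B\le M\sqrt L,\ S_{T,2T}B\in\mathcal A\big)
=\P\big(-B\in\mathcal A,\ \osc S_TB\le M\sqrt L\big)\ge\tfrac34\pi(\mathcal A).
$$
The event on the left is independent of $\Omega_M$. When both occur, \eqref{comp} gives
$$
\osc(S_{2T}f-S_{T,2T}B)\le\osc(S_Tf-B)\le2M\sqrt L
$$
for all $f$, and \eqref{conc} follows. \qed

\begin{Proposition}\label{diam}
There is $c(s)>0$ such that $\P(D_{3T}\le\log32)\ge c(s)$ for all $L\ge1$.
\end{Proposition}
{\bf Proof.} Put $S^*f(x)=\log\int_\R Z_{T,3T}(x,y)e^{f(y)}dy$. By (a), $S^*$ has the law of $S_{2T}$ and is independent of $S_T$. By periodicity,
$$
\int_\T e^{S_{3T}h+f}=\int_\T e^{S_Th+S^*f},\qquad f,h\in C_0 .
$$
With probability bounded below, the event of Lemma \ref{flat} occurs and \eqref{conc} holds for $S^*$. Then $I$ carries at least half of the last integral, for all $f$ and $h$.

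Given $g,h\in C_0$, add a constant to $g$ so that $0\le S_Tg-S_Th\le\log8$ on $I$. It follows that
$$
\frac12\int_\T e^{S_{3T}h+f}\le\int_\T e^{S_{3T}g+f}\le16\int_\T e^{S_{3T}h+f}.
$$
Letting $e^f$ approach a Dirac mass, we get $\osc(S_{3T}g-S_{3T}h)\le\log32$. \qed

\subsection{Convergence to equilibrium for the Burgers equation}

We now prove Theorem \ref{thsbe}. Suppose $0\le g-h\le\log32$, and put $U_t=e^{S_th}$ and $V_t=e^{S_tg}$. Then $U\le V\le32U$. The process
$$
Y_t=U_t+(1-t/T)(V_t-U_t),\qquad0\le t\le T,
$$
satisfies $Y_0=V_0$ and $Y_T=U_T$, and it solves
$$
\partial_tY=\tfrac12\partial_x^2Y+Y(\xi+\psi),\qquad\psi=-\frac{V-U}{TY}.
$$
The control $\psi$ is adapted and $|\psi|\le31/T$. By Girsanov's theorem, $\xi+\psi$ is a white noise under a probability $\P'$ with
$$
H(\P'|\P)\le\frac{31^2L}{2T}\le\frac{500}s .
$$
By uniqueness for the stochastic heat equation, $U_T$ has under $\P'$ the law that $V_T$ has under $\P$. The Bretagnolle--Huber inequality bounds the total variation distance between $\P$ and $\P'$ by $1-\frac12e^{-H(\P'|\P)}$. Hence $P_T(g,\cdot)$ and $P_T(h,\cdot)$ are within $1-\frac12e^{-500/s}$.

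Combining this with Proposition \ref{diam}, we obtain
$$
d_L(4sL^{3/2})\le1-\tfrac12\,c(s)\,e^{-500/s}\qquad\mbox{for all }L\ge1 .
$$
This is \eqref{nocut}. Taking $s=1$ and using submultiplicativity gives the upper bound on $d_L$. The bounds in $L^p(\pi)$ and the lower bounds follow exactly as in Section \ref{concl}. One uses (d) in place of \eqref{rev}, \eqref{vW} in place of Lemma \ref{equil}, and the Cameron--Martin formula $H(\pi^z|\pi)=\frac12\int_\T|z'|^2$ in place of \eqref{CM}. \qed

\end{document}
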